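\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}

\begin{document}

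\begin{center}
{\LARGE\bf Solid ergodicity for actions with\\[0.5ex] completely positive entropy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every action of a sofic group with completely positive entropy is solidly ergodic: each subequivalence relation of its orbit equivalence relation splits into a hyperfinite part and countably many strongly ergodic parts. The same holds for free ergodic actions of arbitrary countable groups with completely positive outer Rokhlin entropy. For Bernoulli actions, this decomposition is a theorem of Chifan and Ioana. More generally, we show that every free ergodic action is solid relative to its Pinsker factor.
\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group and let $G\actson (X,\mu)$ be a probability measure preserving (pmp) action, with orbit equivalence relation
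\[
\cR=\{(x,gx):x\in X,\ g\in G\}.
\]
The action is called \emph{solidly ergodic} if for every subequivalence relation $\cS\subset\cR$ there is a partition of $X$ into countably many $\cS$-invariant sets $X_0,X_1,\dots$ such that $\cS|_{X_0}$ is hyperfinite and $\cS|_{X_i}$ is strongly ergodic for $i\geq 1$. An equivalent condition is that $Q'\cap L(\cR)$ is amenable for every diffuse von Neumann subalgebra $Q\subset L^\infty(X)$.

Chifan and Ioana \cite{CI08} proved that Bernoulli actions are solidly ergodic. For exact groups, the operator algebraic form of this statement is due to Ozawa \cite{Oza06}. The theorem was extended to a large class of Gaussian actions in \cite{Bou12}, and a version for Bernoulli extensions of equivalence relations was obtained in \cite{BHI15}. All these proofs use the explicit form of the action, either to construct a boundary or to construct a deformation to which Popa's spectral gap argument \cite{Pop08} applies.

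Entropy provides an intrinsic way of saying that an action is as random as a Bernoulli action. Sofic entropy was developed in \cite{Bow10,KL11}, and Rokhlin entropy, which makes sense for all countable groups, in \cite{Sew14}. An action has \emph{completely positive entropy} (CPE) if each of its nontrivial factors has positive entropy. For $G=\Z$ these are the Kolmogorov automorphisms. Bernoulli actions of sofic groups are CPE by \cite{Ker14}. Further examples include many algebraic actions \cite{Hay21}, actions that are not factors of Bernoulli actions \cite{AB16}, and actions without a direct Bernoulli factor \cite{ABS23}.

Complete positivity of entropy and solid ergodicity are two of the main properties that factors of Bernoulli actions are known to have (see the introduction of \cite{Hay19}), and one may ask whether the first implies the second. Hayes \cite{Hay14,Hay15} and Seward \cite{Sew18} went part of the way. They showed, for sofic entropy and for Rokhlin entropy respectively, that complete positivity forces the Koopman representation on $L^2(X)\ominus\mathbb{C}1$ to embed in a multiple of the regular representation. Hence every nonamenable \emph{subgroup} of $G$ acts strongly ergodically. However, this property of the Koopman representation does not control general subequivalence relations (see Remark \ref{rem:percolation}), and to our knowledge the question has remained open even for free groups. Our first main result answers it.

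\begin{letterthm}\label{thm:A}
Let $G$ be a countably infinite group and let $G\actson(X,\mu)$ be a pmp action that satisfies one of the following conditions.
\begin{enumerate}
\item The group $G$ is sofic and the action has completely positive entropy with respect to some sofic approximation.
\item The action is essentially free and ergodic, and has completely positive outer Rokhlin entropy.
\item Every nontrivial factor has finite stabilizers and positive Rokhlin entropy.
\end{enumerate}
Then $G\actson (X,\mu)$ is solidly ergodic.
\end{letterthm}

For sofic groups, Theorem \ref{thm:A} contains the theorem of Chifan and Ioana. We do not recover their theorem for arbitrary groups, since that would require knowing that Bernoulli actions have positive Rokhlin entropy.

We deduce Theorem \ref{thm:A} from a result that has no entropy assumption. For a Borel map $q\colon X\to[0,1)$, put
\begin{equation}\label{eq:Rq}
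\cR_q=\{(x,y)\in\cR: q(x)=q(y)\}.
\end{equation}
Let $\cF$ be a factor, that is, a $G$-invariant sub-$\sigma$-algebra. We say that $X$ is \emph{solid over} $\cF$ if $\cR_q|_A$ is hyperfinite for all $q$ and all Borel sets $A\subset X$ such that the conditional distributions of $q|_A$ given $\cF$ have no atoms. Solidity over the trivial factor implies solid ergodicity, and solidity over $\cF$ implies solidity over every larger factor.

\begin{letterthm}\label{thm:B}
Let $G$ be a countably infinite group and let $G\actson(X,\mu)$ be an ergodic pmp action with finite stabilizers. Then the outer Rokhlin Pinsker factor contains a factor $\cF$ such that $X$ is solid over $\cF$ and such that the action associated with $\cF$ has infinite stabilizers or zero Rokhlin entropy.

In particular, $X$ is solid over its outer Rokhlin Pinsker factor. If $G$ is sofic, then $X$ is solid over the Pinsker factor of every sofic approximation.
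\end{letterthm}

The proof has two steps. Suppose that $\cR_q$ is not hyperfinite. Then it contains a graph of exponential growth, and we can record the digits of $q$ on sparser and sparser subsets of this graph. This produces a decreasing sequence of factors $\cF_n$, whose intersection is the outer Pinsker factor, such that each $\cF_n$ determines $q$ on the graph up to countably many choices. The main difficulty is that this last property does not pass to decreasing intersections in general. In the second step we view the square root of the conditional distribution of $q$ given $\cF_n$ as a vector in a Hilbert space. By the reverse martingale theorem it is almost annihilated by a Laplacian with $\cF_m$-measurable coefficients, uniformly in $m\geq n$. A spectral gap argument, in the spirit of \cite{Pop08}, then shows that the conditional distribution barely changes between $\cF_n$ and $\cF_m$, so that its atoms survive in the limit.

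We give two applications. The first covers, in particular, all expansive principal algebraic actions of sofic groups.

\begin{lettercor}\label{cor:C}
Let $G$ be a countably infinite group.
\begin{enumerate}
\item Suppose that $G$ is sofic and that $f\in M_n(\Z G)$ is invertible as a convolution operator on $\ell^2(G)^{\oplus n}$. Then the action of $G$ on the Pontryagin dual of $(\Z G)^{\oplus n}/(\Z G)^{\oplus n}f$, with its Haar measure, is solidly ergodic.
\item If the orbit equivalence relation of an essentially free ergodic pmp action of $G$ is isomorphic to a product of two nonhyperfinite pmp equivalence relations, then the action has zero Rokhlin entropy.
\end{enumerate}
\end{lettercor}

\section{Preliminaries}

Throughout, $G$ is a countably infinite group and $G\actson(X,\mu)$ is a pmp action on a standard probability space. Sets, $\sigma$-algebras and equivalence relations are considered up to null sets, and functions in $L^2(X)$ and $\ell^2(G)$ are real valued.

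\subsection{Factors and entropy}

Each factor $\cF$ comes from an equivariant map $\pi\colon X\to Y$ onto another pmp action. The conditional expectation $E_\cF$ commutes with $G$. If an action is ergodic, the cardinality of the stabilizer of a point is essentially constant, so the action has either \emph{finite stabilizers} or \emph{infinite stabilizers}. The action on one point is of the second kind.

For a countable partition $\alpha$ of $X$, we write $H(\alpha)$ for its Shannon entropy and $\sigma_G(\alpha)$ for the factor that it generates. We will use the standard fact that if $\sum_nH(\alpha_n)<\infty$, then $\bigvee_n\alpha_n$ is again a countable partition, and
\begin{equation}\label{eq:join}
H\Big(\bigvee_n\alpha_n\Big)\leq\sum_nH(\alpha_n).
\end{equation}

Assume that the action is ergodic. Its \emph{Rokhlin entropy} is the infimum of $H(\alpha)$ over all $\alpha$ for which $\sigma_G(\alpha)$ is the Borel $\sigma$-algebra. For a factor $\cE$, let $\overline{\cE}$ be the family of all Borel sets $B$ such that for every $\eps>0$ there is a partition $\alpha$ with $H(\alpha)<\eps$ and $B\in\cE\vee\sigma_G(\alpha)$. When $\cE$ is trivial, $\overline\cE$ is the \emph{outer Rokhlin Pinsker factor} $\Pi(X)$. The action has \emph{completely positive outer Rokhlin entropy} if $\Pi(X)$ is trivial.

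\begin{lemma}\label{lem:closure}
Let $\cE$ be a factor of an ergodic action $G\actson(X,\mu)$.
\begin{enumerate}
\item The family $\overline\cE$ is a factor, and for every $\eps>0$ there is a partition $\alpha$ with $H(\alpha)<\eps$ and $\overline\cE\subset\cE\vee\sigma_G(\alpha)$. In particular, $\overline{\overline\cE}=\overline\cE$, and the action has zero Rokhlin entropy if $\Pi(X)$ is the Borel $\sigma$-algebra.
\item Suppose that $f_k\to f$ in $L^2(X)$, that $f_k$ is $\cE\vee\sigma_G(\alpha_k)$-measurable and that $H(\alpha_k)\to0$. Then $f$ is $\overline\cE$-measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:join}, any countable subfamily of $\overline\cE$ lies in a single factor $\cE\vee\sigma_G(\alpha)$ with $H(\alpha)<\eps$. So $\overline\cE$ is an invariant $\sigma$-algebra. It is countably generated up to null sets, and 1 follows. For 2, apply \eqref{eq:join} to a subsequence along which $\sum H(\alpha_k)<\eps$.
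\end{proof}

We need only two facts about sofic entropy, both valid for every sofic approximation. First, if an action has positive sofic entropy, then the points with finite stabilizer have positive measure \cite[Theorem 1.1]{Mey15}. Second, sofic entropy is at most Rokhlin entropy (see \cite[Corollary 1.12]{AS17}). The \emph{Pinsker factor} of a sofic approximation is the largest factor whose sofic entropy is at most zero, see \cite{Hay15}.

\subsection{Relative solidity}\label{sec:solid}

We refer to \cite{KM04} for the following facts on pmp equivalence relations. Hyperfiniteness passes to subrelations, restrictions and increasing unions. If the restriction to a set is hyperfinite, then so is the restriction to its saturation. We call $\cS$ \emph{nowhere hyperfinite on} $A$ if $\cS|_B$ is nonhyperfinite for every nonnull $B\subset A$. If $\cS|_A$ is not hyperfinite, then $\cS$ is nowhere hyperfinite on some nonnull subset of $A$.

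Let $\cF$ be a factor, $A\subset X$ a Borel set and $q\colon X\to[0,1)$ a Borel map. The \emph{conditional distributions} of $q|_A$ given $\cF$ form the $\cF$-measurable family of finite measures $\nu_x$ on $[0,1)$ determined by
\[
\nu_x(I)=E_\cF(1_{A\cap q^{-1}(I)})(x).
\]
We say that $q|_A$ is \emph{diffuse over} $\cF$ if a.e.\ $\nu_x$ has no atoms, and \emph{discrete over} $\cF$ if a.e.\ $\nu_x$ is purely atomic. The atoms of $\nu_x$ can be enumerated measurably. So $q|_A$ is discrete over $\cF$ if and only if there are $\cF$-measurable maps $a_j\colon X\to[0,1)$ such that
\[
q(x)\in\{a_1(x),a_2(x),\dots\}\quad\text{for a.e. }x\in A.
\]
For the same reason, every $A$ splits into a part on which $q$ is discrete and a part on which $q$ is diffuse. Both properties pass to subsets of $A$, they hold simultaneously only if $A$ is null, and discreteness passes to larger factors. It follows that the following two conditions are equivalent. The first is our definition of solidity over $\cF$.
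\begin{itemize}
\item If $q|_A$ is diffuse over $\cF$, then $\cR_q|_A$ is hyperfinite.
\item If $\cR_q$ is nowhere hyperfinite on $A$, then $q|_A$ is discrete over $\cF$.
\end{itemize}
By \cite[Proposition 6]{CI08}, an action is solidly ergodic if and only if $\cR_q$ is hyperfinite whenever $q_*\mu$ has no atoms. Thus an action that is solid over the trivial factor is solidly ergodic.

\subsection{Expanding graphs}

Let $q\colon X\to[0,1)$ be Borel, let $A\subset X$ be nonnull and let $K\subset G$ be a finite symmetric set containing $e$. For $g\in K$, put
\[
D_g=\{x\in A\cap g^{-1}A: q(gx)=q(x)\},
\]
so that $gD_g=D_{g^{-1}}$. Let $\cG(q,A,K)$ be the graph on $A$ that joins $x$ to $gx$ whenever $g\in K$, $x\in D_g$ and $gx\neq x$. Its degrees are at most $|K|$, and $q$ is constant on its components. We call this graph \emph{expanding} if there is a $c>0$ such that, after discarding an invariant null set, every finite set $V\subset A$ is joined to $A\setminus V$ by at least $c|V|$ edges.

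\begin{lemma}\label{lem:expanding}
If $\cR_q|_{A'}$ is not hyperfinite, then $\cG(q,A,K)$ is expanding for some nonnull $A\subset A'$ and some $K$.

If $\cG(q,A,K)$ is expanding, there are $\theta>1$ and $\kappa>0$ with the following properties. Balls of radius $k$ in the graph have at least $\theta^k$ points. For a.e.\ $x\in X$ and every finitely supported $\xi\colon G\to\mathbb{R}$,
\begin{equation}\label{eq:poincare}
\sum_{h\in G}\sum_{g\in K}1_{D_g}(hx)\,|\xi(gh)-\xi(h)|^2\geq\kappa\sum_{h\in G}1_A(hx)\,\xi(h)^2.
\end{equation}
\end{lemma}

\begin{proof}
The relation $\cR_q|_{A'}$ is an increasing union of relations generated by graphs $\cG(q,A',K)$, so one of these graphs is not hyperfinite. By the theorem of Kaimanovich and Elek (\cite{Kai97}, \cite[Proposition 2.2]{Ele12}), a measure preserving graph of bounded degree is hyperfinite if, in each of its induced Borel subgraphs, almost every component has isoperimetric constant zero. So in some induced subgraph, and for some $c>0$, the components with edge isoperimetric constant at least $c$ form a nonnull set. Let $A$ be this set.

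Now let $\cG(q,A,K)$ be expanding with constant $c$. The growth estimate holds with $\theta=1+c/|K|$. Put $\kappa=c^2/(2|K|)$. The discrete Cheeger inequality \cite{Dod84} says that
\[
\sum_{\text{edges }\{y,z\}}|\zeta(y)-\zeta(z)|^2\geq\kappa\sum_{y\in A}\zeta(y)^2
\]
for every finitely supported $\zeta$. Apply it to $\zeta(y)=(\sum_{h:hx=y}\xi(h)^2)^{1/2}$. The map $h\mapsto gh$ is a bijection from $\{h:hx=y\}$ onto $\{h:hx=gy\}$, so that
\[
|\zeta(gy)-\zeta(y)|^2\leq\sum_{h:hx=y}|\xi(gh)-\xi(h)|^2.
\]
This gives \eqref{eq:poincare}.
\end{proof}

\subsection{Tempered extensions}

Let $\cF$ be a factor. A \emph{symmetric $\cF$-kernel} $T$ is a family $(t_g)_{g\in G}$ of bounded $\cF$-measurable functions, only finitely many of them nonzero, such that $t_{g^{-1}}(gx)=t_g(x)$. It defines self-adjoint operators $T$ on $L^2(X)$ and $T_x$ on $\ell^2(G)$ by
\[
(Tf)(x)=\sum_{g\in G}t_g(x)f(gx),\qquad (T_x\xi)(h)=\sum_{g\in G}t_g(hx)\xi(gh).
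\]
The operator $T$ commutes with $E_\cF$. The powers $T^k$ are again given by symmetric $\cF$-kernels, with $(T^k)_x=(T_x)^k$. We write $\|T\|_r=\operatorname{ess\,sup}_x\|T_x\|$. This is the norm of $T$ in the reduced crossed product.

\begin{definition}
We say that $X$ is \emph{tempered over} $\cF$ if $\|Tf\|_2\leq\|T\|_r\|f\|_2$ for every symmetric $\cF$-kernel $T$ and every $f\in L^2(X)\ominus L^2(\cF)$.
\end{definition}

\begin{lemma}\label{lem:tempered}
The following statements hold.
\begin{enumerate}
\item If $X$ is tempered over $\cF$ and $T$ is a symmetric $\cF$-kernel with $T_x\geq0$ for a.e.\ $x$, then $\langle Tf,f\rangle\geq0$ for all $f\in L^2(X)\ominus L^2(\cF)$.
\item If $X$ is tempered over each of the factors $\cF_1\supset\cF_2\supset\cdots$, then $X$ is tempered over $\bigcap_n\cF_n$.
\item Let $\cF'\subset\cF$ be factors and let $Y$ be the action associated with $\cF$. If $X$ is tempered over $\cF$ and $Y$ is tempered over $\cF'$, then $X$ is tempered over $\cF'$.
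\end{enumerate}
\end{lemma}

\begin{proof}
For 1, put $C=\|T\|_r$ and note that $\|C-T\|_r\leq C$. For 2, if $f$ is orthogonal to $L^2(\bigcap_n\cF_n)$, then $f-E_{\cF_n}f\to f$. For 3, the space $L^2(X)\ominus L^2(\cF')$ is the orthogonal sum of $L^2(X)\ominus L^2(\cF)$ and $L^2(\cF)\ominus L^2(\cF')$, and both summands are invariant under symmetric $\cF'$-kernels.
\end{proof}

\section{Solidity along decreasing sequences of factors}

The following theorem is the core of the paper. It does not involve entropy.

\begin{theorem}\label{thm:limit}
Let $\cF_1\supset\cF_2\supset\cdots$ be factors over which $X$ is tempered and put $\cF_\infty=\bigcap_n\cF_n$. Suppose that $\cG(q,A,K)$ is expanding and that $q|_A$ is discrete over $\cF_n$ for every $n\in\N$. Then $q|_A$ is discrete over $\cF_\infty$.
\end{theorem}

\begin{remark}
Nothing of this kind holds for general decreasing sequences of $\sigma$-algebras. A sequence of fair coin tosses $(\omega_i)_{i\geq1}$ is determined up to finitely many choices by $(\omega_i)_{i\geq n}$, for every $n$, while the tail $\sigma$-algebra is trivial.
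\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\kappa$ be as in Lemma \ref{lem:expanding} and write $E_n=E_{\cF_n}$ for $n\in\N\cup\{\infty\}$. Let $\cI_k$ be the partition of $[0,1)$ into half-open dyadic intervals of length $2^{-k}$. For a dyadic interval $I$ and $g\in K$, put
\[
A_I=A\cap q^{-1}(I),\qquad p_n^I=E_n(1_{A_I}),\qquad w_{n,g}^I=E_n(1_{A_I\cap D_g}),\qquad r_{n,g}^I=w_{n,g}^I/p_n^I,
\]
where $r_{n,g}^I=0$ on $\{p_n^I=0\}$. Then $0\leq r^I_{n,g}\leq1$. Since $g(A_I\cap D_g)=A_I\cap D_{g^{-1}}$, we have
\begin{equation}\label{eq:sym}
w^I_{n,g^{-1}}(gx)=w^I_{n,g}(x).
\end{equation}
Define bounded operators $\nabla^I_{n,g}$ on $L^2(X)$ by
\[
(\nabla^I_{n,g}f)(x)=\sqrt{r^I_{n,g^{-1}}(gx)}\,f(gx)-\sqrt{r^I_{n,g}(x)}\,f(x).
\]

\medskip\noindent
{\bf Claim 1.} If $m\in\N$ and $f\in L^2(X)$ vanishes outside $\{p_m^I>0\}$, then
\[
\kappa\,\|f-E_mf\|_2^2\leq\sum_{g\in K}\|\nabla^I_{m,g}f\|_2^2.
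\]

\noindent{\it Proof of Claim 1.} We drop the indices $I$ and $m$ from $p,w,r$ and $\nabla$, and put $P=\{p>0\}$. Fix a finitely supported $\xi\colon G\to\mathbb{Q}$ and apply \eqref{eq:poincare} to $h\mapsto1_{A_I}(hx)\xi(h)$. If $hx\in D_g$, then $hx\in A_I$ if and only if $ghx\in A_I$. So we obtain \eqref{eq:poincare} for $\xi$, with $D_g$ and $A$ replaced by $A_I\cap D_g$ and $A_I$. Applying $E_m$ gives
\begin{equation}\label{eq:averaged}
\sum_{h\in G}\sum_{g\in K}w_g(hx)\,|\xi(gh)-\xi(h)|^2\geq\kappa\sum_{h\in G}p(hx)\,\xi(h)^2.
\end{equation}
For a.e.\ $x$ this holds for all finitely supported rational $\xi$ at once, and hence for all finitely supported real $\xi$.

The positive operator $\Delta=\sum_{g\in K}\nabla_g^*\nabla_g$ is given by a symmetric $\cF_m$-kernel, namely
\[
(\Delta f)(x)=2\sum_{g\in K}r_g(x)f(x)-2\sum_{g\in K}\sqrt{r_g(x)\,r_{g^{-1}}(gx)}\,f(gx).
\]
Let $\zeta\in\ell^2(G)$ be finitely supported. Put $\xi(h)=\zeta(h)/\sqrt{p(hx)}$ if $hx\in P$, and $\xi(h)=0$ otherwise. By \eqref{eq:sym} and \eqref{eq:averaged},
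\begin{align*}
\langle\Delta_x\zeta,\zeta\rangle&=\sum_{h\in G}\sum_{g\in K}\Big|\sqrt{r_{g^{-1}}(ghx)}\,\zeta(gh)-\sqrt{r_g(hx)}\,\zeta(h)\Big|^2\\
&=\sum_{h\in G}\sum_{g\in K}w_g(hx)\,|\xi(gh)-\xi(h)|^2\geq\kappa\sum_{h\in G}1_P(hx)\,\zeta(h)^2.
\end{align*}
Thus $(\Delta-\kappa1_P)_x\geq0$ for a.e.\ $x$. The function $f_0=f-E_mf$ is orthogonal to $L^2(\cF_m)$ and vanishes outside $P$. Lemma \ref{lem:tempered} gives $\langle\Delta f_0,f_0\rangle\geq\kappa\|f_0\|_2^2$. Since $\Delta$ is positive and commutes with $E_m$, we also have $\langle\Delta f,f\rangle\geq\langle\Delta f_0,f_0\rangle$. This proves the claim.

\medskip
Let $\cQ_k$ be the finite $\sigma$-algebra whose atoms are $X\setminus A$ and the sets $A_I$, $I\in\cI_k$. Put $\cQ=\bigvee_k\cQ_k$ and
\[
u_{n,g}=E(1_{D_g}\mid\cF_n\vee\cQ),\qquad \delta_n=\frac4\kappa\,\sup_{n\leq m<\infty}\ \sum_{g\in K}\|u_{m,g}-u_{n,g}\|_1.
\]
The $\sigma$-algebras $\cF_n\vee\cQ$ decrease. By the reverse martingale theorem, $(u_{n,g})_n$ is a Cauchy sequence in $L^1(X)$, so $\delta_n\to0$. We will not need to identify its limit. Finally, define
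\[
\Phi_k(n,m)=\sum_{I\in\cI_k}\int_X\sqrt{p_n^I\,p_m^I}\,d\mu.
\]
By the Cauchy--Schwarz inequality, $\Phi_k(n,m)$ is nonincreasing in $k$.

\medskip\noindent
{\bf Claim 2.} For all $k,n\in\N$ we have $\Phi_k(n,\infty)\geq\mu(A)-\delta_n$.

\medskip\noindent
{\it Proof of Claim 2.} Fix $n\leq m<\infty$ and a dyadic interval $I$, and put $f=\sqrt{p_n^I}$. Since $E_m(p_n^I)=p_m^I$, the function $f$ vanishes outside $\{p_m^I>0\}$. Jensen's inequality gives $0\leq E_mf\leq\sqrt{p_m^I}$, so that
\begin{equation}\label{eq:lower}
\|f-E_mf\|_2^2=\mu(A_I)-\|E_mf\|_2^2\geq\mu(A_I)-\int_X\sqrt{p_n^I\,p_m^I}\,d\mu.
\end{equation}
On the other hand, \eqref{eq:sym} says that $\nabla^I_{n,g}f=0$. Therefore
\[
(\nabla^I_{m,g}f)(x)=b_{g^{-1}}(gx)-b_g(x),\qquad\text{where }b_g=\Big(\sqrt{r^I_{m,g}}-\sqrt{r^I_{n,g}}\Big)\sqrt{p_n^I}.
\]
Using that $|\sqrt s-\sqrt t|^2\leq|s-t|$ and that $r^I_{m,g}$ and $r^I_{n,g}$ are both $\cF_n$-measurable, we find
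\begin{equation}\label{eq:upper}
\sum_{g\in K}\|\nabla^I_{m,g}f\|_2^2\leq4\sum_{g\in K}\|b_g\|_2^2\leq4\sum_{g\in K}\int_{A_I}|r^I_{m,g}-r^I_{n,g}|\,d\mu.
\end{equation}
For $I\in\cI_l$, the function $r^I_{n,g}$ agrees on $A_I$ with $E(1_{D_g}\mid\cF_n\vee\cQ_l)$, and likewise for $m$. Combine Claim 1 with \eqref{eq:lower} and \eqref{eq:upper}, and sum over $I\in\cI_l$. For every $l\geq k$ we get
\begin{align*}
\mu(A)-\Phi_k(n,m)&\leq\mu(A)-\Phi_l(n,m)\\
&\leq\frac4\kappa\sum_{g\in K}\big\|E(1_{D_g}\mid\cF_m\vee\cQ_l)-E(1_{D_g}\mid\cF_n\vee\cQ_l)\big\|_1.
\end{align*}
Let $l\to\infty$, with $k,n,m$ fixed. The martingale convergence theorem yields $\mu(A)-\Phi_k(n,m)\leq\delta_n$. Now let $m\to\infty$. Since $p_m^I\to p_\infty^I$ a.e.\ for each of the finitely many $I\in\cI_k$, the claim follows.

\medskip
To conclude, let $\nu$ and $\nu'$ be measures on $[0,1)$ of total mass at most $1$. Suppose that $\nu$ is purely atomic and let $a(\nu')$ be the total mass of the atoms of $\nu'$. Then
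\begin{equation}\label{eq:affinity}
\lim_{k\to\infty}\sum_{I\in\cI_k}\sqrt{\nu(I)\nu'(I)}\leq\sqrt{\|\nu\|\,a(\nu')}.
\end{equation}
Indeed, take a finite set $\Lambda$ with $\nu([0,1)\setminus\Lambda)<\eps$. By the Cauchy--Schwarz inequality, the intervals that miss $\Lambda$ contribute at most $\sqrt\eps$. The contribution of the others tends to $\sum_{t\in\Lambda}\sqrt{\nu(\{t\})\nu'(\{t\})}$, which is at most the right hand side of \eqref{eq:affinity}.

Let $\nu_x^n$ be the conditional distributions of $q|_A$ given $\cF_n$, so that $\nu_x^n(I)=p_n^I(x)$ and $\int\|\nu^n_x\|\,d\mu(x)=\mu(A)$. For finite $n$ they are purely atomic by assumption. Claim 2, \eqref{eq:affinity} and dominated convergence give
\[
\mu(A)-\delta_n\leq\int_X\sqrt{\|\nu_x^n\|\,a(\nu_x^\infty)}\,d\mu(x)\leq\Big(\mu(A)\int_Xa(\nu^\infty_x)\,d\mu(x)\Big)^{1/2}.
\]
Letting $n\to\infty$, we get $\int a(\nu_x^\infty)\,d\mu(x)\geq\mu(A)=\int\|\nu_x^\infty\|\,d\mu(x)$. So a.e.\ $\nu_x^\infty$ is purely atomic.
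\end{proof}

\begin{corollary}\label{cor:intersection}
If $X$ is tempered and solid over each of the factors $\cF_1\supset\cF_2\supset\cdots$, then $X$ is tempered and solid over $\cF_\infty=\bigcap_n\cF_n$.
\end{corollary}

\begin{proof}
Temperedness follows from Lemma \ref{lem:tempered}. Suppose that $q|_{A'}$ is diffuse over $\cF_\infty$ and that $\cR_q|_{A'}$ is not hyperfinite. After replacing $A'$ by a nonnull subset, $\cR_q$ is nowhere hyperfinite on $A'$. Then $q|_{A'}$ is discrete over every $\cF_n$. Lemma \ref{lem:expanding} provides an expanding graph $\cG(q,A,K)$ with $A\subset A'$. By Theorem \ref{thm:limit}, $q|_A$ is discrete over $\cF_\infty$. This is a contradiction, because $A$ is nonnull.
\end{proof}

\section{Solidity over Pinsker factors: proof of Theorems \ref{thm:A} \& \ref{thm:B}}

We first treat the outer Pinsker factor. Theorem \ref{thm:B} will follow by a minimality argument.

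\begin{theorem}\label{thm:outer}
Let $G\actson(X,\mu)$ be ergodic with finite stabilizers. Then $X$ is tempered and solid over $\Pi(X)$.
\end{theorem}

The next two propositions provide the hypotheses of Theorem \ref{thm:limit}. The first is a weak form of Seward's theorem on the relative Koopman representation \cite[Theorem 4.1]{Sew18}, whose sofic counterpart is due to Hayes \cite{Hay15}. We include a direct proof of the form that we need. The second uses the idea, familiar from \cite{Sew14}, of moving information along a subequivalence relation to a set of small measure.

\begin{proposition}\label{prop:gap}
Let $G\actson(X,\mu)$ be ergodic with finite stabilizers and let $\cF$ be a factor with $\overline\cF=\cF$. Then $X$ is tempered over $\cF$.
\end{proposition}

\begin{proposition}\label{prop:coding}
Suppose that $\cG(q,A,K)$ is expanding. There are finite partitions $\alpha_k$ with $\sum_kH(\alpha_k)<\infty$ such that $q|_A$ is discrete over $\cE_n=\bigvee_{k\geq n}\sigma_G(\alpha_k)$ for every $n$.
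\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $s$ be the cardinality of almost every stabilizer and let $T$ be a symmetric $\cF$-kernel. It suffices to show, for every $\lambda>\|T\|_r$, that the spectral subspace of $T$ corresponding to $\{t:|t|\geq\lambda\}$ is contained in $L^2(\cF)$. After rescaling, $\lambda=1$ and $\|T\|_r<\rho<1$ for some $\rho$. Let $f$ be a unit vector in this spectral subspace and let $M\geq1$ be the norm of $T$ on $L^2(X)$. We will approximate $f$ using partitions of small entropy.

Fix $k\geq1$ and put $\eta=(2M)^{-k}$ and $\eps=\rho^k$. We can write $f=T^kf_k$ with $\|f_k\|_2\leq1$. Let $N\colon X\to\Z$ be obtained by rounding $f_k/\eta$ towards zero. Then $|\eta N|\leq|f_k|$ and
\begin{equation}\label{eq:rounding}
\|\eta T^kN-f\|_2\leq M^k\eta=2^{-k}.
\end{equation}
Let $(t_g)$ be the kernel of $T^k$ and let $L\subset G$ be a finite set outside of which it vanishes. For a.e.\ $x$,
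\begin{equation}\label{eq:row}
\sum_{g\in G}t_g(x)^2=\|(T_x)^k\delta_e\|^2\leq\rho^{2k}.
\end{equation}

A Borel graph of bounded degree has a proper Borel coloring with finitely many colors \cite{KST99}. So there is a finite Borel partition of $X$ such that, for every $x$, distinct points of $Lx$ lie in distinct cells. Let $B$ be a random union of cells, where each cell is included independently with probability $\eps$, and write $\mathbb{E}$ for the expectation over $B$. Let $\alpha_B$ be the partition of $X$ into the level sets of $1_BN$ and put
\[
f_B=\eps^{-1}\eta\,T^k(1_BN).
\]
This function is $\cF\vee\sigma_G(\alpha_B)$-measurable. For fixed $x$, the variables $1_B(y)$, $y\in Lx$, are independent. Each $y$ equals $gx$ for at most $s$ elements $g$. Hence
\begin{align*}
\mathbb{E}\,\|f_B-\eta T^kN\|_2^2&=\frac{1-\eps}{\eps}\int_X\sum_{y\in Lx}\Big(\sum_{g:gx=y}t_g(x)\Big)^2\eta^2N(y)^2\,d\mu(x)\\
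&\leq\frac s\eps\int_X\sum_{g\in G}t_g(x)^2f_k(gx)^2\,d\mu(x)\\
&=\frac s\eps\int_Xf_k(y)^2\sum_{g\in G}t_{g^{-1}}(y)^2\,d\mu(y)\leq s\rho^k,
\end{align*}
where we used the symmetry of the kernel and \eqref{eq:row}.

Define $\gamma(0)=1-\eps$ and $\gamma(j)=\eps/(4j^2)$ for $j\in\Z\setminus\{0\}$. Since $\sum_j\gamma(j)\leq1$, Gibbs' inequality gives
\[
H(\alpha_B)\leq-\int_X\log\gamma(1_BN)\,d\mu\leq-\log(1-\eps)+\int_B\big(\log(4/\eps)+2\log(1+|N|)\big)\,d\mu.
\]
As $\|N\|_1\leq\eta^{-1}$, it follows from Jensen's inequality that
\[
\mathbb{E}\,H(\alpha_B)\leq-\log(1-\eps)+\eps\big(\log(4/\eps)+2\log(1+\eta^{-1})\big)=O(k\rho^k).
\]
So for each $k$ we can choose $B=B_k$ such that $H(\alpha_B)+\|f_B-\eta T^kN\|_2^2=O(k\rho^k)$. By \eqref{eq:rounding} we have $f_{B_k}\to f$, while $H(\alpha_{B_k})\to0$. Lemma \ref{lem:closure} shows that $f$ is measurable with respect to $\overline\cF=\cF$.
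\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coding}]
Distances refer to the graph $\cG(q,A,K)$. By \cite{KST99}, there is a Borel set $B_k\subset A$ that is maximal among the sets whose points are at pairwise distance greater than $2k$. The balls of radius $k$ around the points of $B_k$ are disjoint. Since the action preserves $\mu$, Lemma \ref{lem:expanding} gives $\mu(B_k)\leq\theta^{-k}$.

By maximality, there is a Borel map $g_k\colon A\to K^{2k}$ such that $g_k(x)x$ lies in $B_k$ and in the component of $x$. Let $d_k(x)$ be the dyadic interval of length $2^{-k}$ that contains $q(x)$. Let $\alpha_k$ consist of $X\setminus B_k$ and the level sets of the map
\[
B_k\ni x\mapsto(d_k(x),g_{k+1}(x)).
\]
Then
\[
H(\alpha_k)\leq H(\{B_k,X\setminus B_k\})+\theta^{-k}\big(k\log2+(2k+2)\log|K|\big)=O(k\theta^{-k}),
\]
which is summable.

Fix $n$. For $x\in B_n$, define $x_n=x$ and $x_{k+1}=g_{k+1}(x_k)x_k$ for $k\geq n$. By induction, $x_k\in B_k$ and $x_k=h_k(x)x$ for an $\cE_n$-measurable map $h_k\colon B_n\to G$. Since $q(x_k)=q(x)$, the map $x\mapsto d_k(x)=d_k(x_k)$ is $\cE_n$-measurable on $B_n$ for every $k\geq n$. Hence $a=q1_{B_n}$ is $\cE_n$-measurable. For $x\in A$ we have $q(x)=a(g_n(x)x)\in\{a(gx):g\in G\}$. So $q|_A$ is discrete over $\cE_n$.
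\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outer}]
By Lemma \ref{lem:closure} and Proposition \ref{prop:gap}, $X$ is tempered over $\Pi(X)$. Suppose that $q|_{A'}$ is diffuse over $\Pi(X)$ and that $\cR_q|_{A'}$ is not hyperfinite. Choose an expanding graph $\cG(q,A,K)$ with $A\subset A'$. Take $\alpha_k$ and $\cE_n$ as in Proposition \ref{prop:coding} and put $\cF_n=\overline{\cE_n}$. These factors decrease, $X$ is tempered over each of them by Proposition \ref{prop:gap}, and $q|_A$ is discrete over each of them.

Given $\eps>0$, choose $n$ with $\sum_{k\geq n}H(\alpha_k)<\eps$. By Lemma \ref{lem:closure} and \eqref{eq:join}, $\cF_n$ is contained in $\sigma_G(\beta)$ for a partition $\beta$ with $H(\beta)<2\eps$. Therefore $\bigcap_n\cF_n\subset\Pi(X)$. Theorem \ref{thm:limit} now shows that $q|_A$ is discrete over $\Pi(X)$. Since $A\subset A'$ is nonnull, this is a contradiction.
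\end{proof}

For nonamenable groups entropy can increase under factor maps, so we cannot conclude that the action associated with $\Pi(X)$ has zero entropy. We therefore need to descend to smaller factors, for which we use the following lemma.

\begin{lemma}\label{lem:transitive}
Let $\cF'\subset\cF$ be factors and suppose that the action $Y$ associated with $\cF$ has finite stabilizers. If $X$ is solid over $\cF$ and $Y$ is solid over $\cF'$, then $X$ is solid over $\cF'$.
\end{lemma}

\begin{proof}
Let $\pi\colon X\to Y$ be the factor map, let $(\mu_y)_{y\in Y}$ be the disintegration of $\mu$ and let $\cR^Y$ be the orbit equivalence relation of $Y$. Suppose that $\cR_q$ is nowhere hyperfinite on $A$. Then $q|_A$ is discrete over $\cF$. So there are Borel maps $a_j\colon Y\to[0,1)$ such that the sets
\[
A_j=\{x\in A:q(x)=a_j(\pi(x))\}
\]
cover $A$. Put $Y_j=\{y\in Y:\mu_y(A_j)>0\}$.

We claim that $\cR^Y_{a_j}$ is nowhere hyperfinite on $Y_j$. Otherwise, its restriction to a nonnull set $Z\subset Y_j$ is an increasing union of equivalence relations $\cS_i$ with finite classes. The set $W=A_j\cap\pi^{-1}(Z)$ is nonnull and $q=a_j\circ\pi$ on $W$. So $\cR_q|_W$ is the increasing union of the relations
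\[
\{(x,x')\in\cR_q|_W:(\pi(x),\pi(x'))\in\cS_i\}.
\]
Since $Y$ has finite stabilizers, $\pi$ is finite-to-one on almost every orbit, and these relations have finite classes. Thus $\cR_q|_W$ is hyperfinite, which is a contradiction.

It follows that $a_j|_{Y_j}$ is discrete over $\cF'$. As $\pi(x)\in Y_j$ for a.e.\ $x\in A_j$, also $q|_{A_j}$ is discrete over $\cF'$. This holds for every $j$, so $q|_A$ is discrete over $\cF'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathfrak F$ be the family of all factors contained in $\Pi(X)$ over which $X$ is tempered and solid. It is nonempty by Theorem \ref{thm:outer}. By Corollary \ref{cor:intersection}, it is closed under intersections of decreasing sequences.

We first show that $\mathfrak F$ has a minimal element. Fix an orthonormal basis $(e_i)_{i\geq1}$ of $L^2(X)$. The function $\varphi(\cE)=\sum_i2^{-i}\|E_\cE e_i\|_2^2$ is strictly increasing with respect to inclusion. Starting from $\cF_1=\Pi(X)$, choose $\cF_{n+1}\subset\cF_n$ in $\mathfrak F$ with
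\[
\varphi(\cF_{n+1})\leq\inf\{\varphi(\cE):\cE\in\mathfrak F,\ \cE\subset\cF_n\}+1/n.
\]
Then $\cF=\bigcap_n\cF_n$ belongs to $\mathfrak F$. If $\cE\subset\cF$ belongs to $\mathfrak F$, then $\varphi(\cF)\leq\varphi(\cE)+1/n$ for all $n$, so that $\cE=\cF$.

Let $Y$ be the action associated with $\cF$. It is ergodic. Suppose that it has finite stabilizers. By Theorem \ref{thm:outer}, $Y$ is tempered and solid over its own outer Pinsker factor $\Pi(Y)$, which we view as a factor of $X$ contained in $\cF$. Lemmas \ref{lem:tempered} and \ref{lem:transitive} show that $\Pi(Y)\in\mathfrak F$. By minimality $\Pi(Y)=\cF$, so $Y$ has zero Rokhlin entropy by Lemma \ref{lem:closure}. This proves the first assertion.

If $G$ is sofic, then in both cases $Y$ has sofic entropy at most zero, for every sofic approximation. So $\cF$ is contained in the corresponding Pinsker factor, and $X$ is solid over that factor as well.
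\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $X$ is not a single point. By Section \ref{sec:solid}, it suffices to show that $X$ is solid over the trivial factor. In case 2 this is Theorem \ref{thm:outer}.

In cases 1 and 3 the action is ergodic. Otherwise it would have a two-point factor on which $G$ acts trivially, and such a factor has infinite stabilizers and hence sofic entropy at most zero. So all factors are ergodic, and the two facts on sofic entropy from Section 2.1 show that condition 1 implies condition 3. Under condition 3, Theorem \ref{thm:B} applies, and the factor $\cF$ that it provides must be trivial.
\end{proof}

\section{Applications: proof of Corollary \ref{cor:C}}

\begin{proof}[Proof of Corollary \ref{cor:C}]
1. Hayes proved in \cite{Hay21} that these actions have completely positive sofic entropy. So Theorem \ref{thm:A} applies.

2. Identify $(X,\cR)$ with $(X_1\times X_2,\cR_1\times\cR_2)$. The relations $\cR_i$ are ergodic and not hyperfinite, so they are nowhere hyperfinite. By Fubini's theorem, the same holds for $\cR_1\times\mathrm{id}$ and $\mathrm{id}\times\cR_2$. Let $q_i$ be the projection onto $X_i$, followed by a Borel injection into $[0,1)$. Then $\cR_{q_1}$ and $\cR_{q_2}$ are nowhere hyperfinite on $X$. By Theorem \ref{thm:B}, both $q_1$ and $q_2$ are discrete over $\Pi(X)$. Hence the conditional measures of $\mu$ over $\Pi(X)$ are purely atomic.

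Let $Y$ be the action associated with $\Pi(X)$. By ergodicity and Rokhlin's skew product theorem, we may write $X=Y\times\{1,\dots,n\}$ with $g(y,i)=(gy,\omega(g,y)i)$, for a cocycle $\omega$ with values in the symmetric group. Since $X$ has no atoms, neither has $Y$. Take a nonnull set $B\subset Y$ and let $\alpha$ consist of the sets $B\times\{i\}$ and the complement of their union. Almost every orbit in $Y$ meets $B$, so $\Pi(X)\vee\sigma_G(\alpha)$ is the Borel $\sigma$-algebra. Moreover, $H(\alpha)$ tends to $0$ with the measure of $B$. Thus $\overline{\Pi(X)}=\Pi(X)$ is the Borel $\sigma$-algebra, and the action has zero Rokhlin entropy by Lemma \ref{lem:closure}.
\end{proof}

We end with a standard percolation construction, which shows that Theorem \ref{thm:A} cannot be deduced from the description of the Koopman representation in \cite{Hay14,Sew18}.

\begin{remark}\label{rem:percolation}
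Consider Bernoulli bond percolation on the Cayley tree of $\mathbb{F}_2$, with parameter $1/3<p<1/\sqrt3$. Give each cluster an independent uniform label in $[0,1)$, and give each vertex the label of its cluster. The law of the resulting configuration defines an essentially free pmp action $\mathbb{F}_2\actson(X,\mu)$.

Take two disjoint balls in the tree. Conditionally on the path between them containing a closed edge, the configurations in the two balls are independent and have their unconditional laws. So if $f$ is bounded, has mean zero and depends only on the configuration in a ball, then $|\langle f\circ g,f\rangle|=O(p^{|g|})$. Since $3p^2<1$, these coefficients are square summable. Hence the Koopman representation on the orthogonal complement of the constants embeds in a multiple of the regular representation.

On the other hand, the label $q$ of the identity has a nonatomic distribution, and $\cR_q$ is the cluster equivalence relation. Since $p>1/3$, the cluster of the identity is a tree with infinitely many ends with positive probability. So $\cR_q$ is not hyperfinite by \cite{Ada90}, and the action is not solidly ergodic.
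\end{remark}

\end{document}
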